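\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

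\begin{document}

\title[A Schottky theorem for Abel--Jacobi invariants]{A Schottky theorem for Abel--Jacobi invariants of curves in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study families of abelian varieties of dimension $g\geqslant 4$ that carry a homologically trivial $1$-cycle whose primitive Abel--Jacobi invariant has infinite order. We prove that such a family, if it is Hodge generic, has at most $3g-3$ moduli. This is the sharp form of Nori's vanishing theorem for the very general abelian variety.

We then show that only one family reaches the bound, up to isogeny: the Jacobians. The canonical curve is constructed from the derivative of the normal function. The existence of a cycle behaving like the Ceresa cycle thus characterizes the Jacobian locus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

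\subsection{Background and problem}

\subsubsection{Curves in abelian surfaces.}
Curves of genus $g$ in a fixed linear system on an abelian surface depend on $g-2$ parameters. T.~Blomme \cite{Blo} counts those that pass through $g-2$ points, and proves a multiple cover formula for these counts. The formula for general insertions has since been proved by Blomme and F.~Carocci \cite{BC}.

The number $g-2$ has a meaning in Hodge theory. Keeping the periods of $k$ holomorphic differentials fixed imposes
$$d_k=kg-\tbinom{k}{2}$$
conditions on a period matrix. For $k=1,2,3$, this leaves $2g-3$, $g-2$ and $0$ of the $3g-3$ moduli of a curve. For $4\leqslant k\leqslant g$ the count is negative. In abelian varieties of dimension at least $4$, the first problem is therefore to know which of them contain curves that differ in an essential way from complete intersections. We address this problem at the level of Abel--Jacobi invariants. The three numbers $2g-3$, $g-2$ and $0$ govern the proof, which is Hodge-theoretic rather than tropical.

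\subsubsection{Abel--Jacobi invariants.}
Let $A$ be a polarized complex abelian variety of dimension $g\geqslant3$, and let $H^3_\pr$ be its primitive cohomology in degree $3$. A homologically trivial $1$-cycle bounds a $3$-chain. Integration over this chain gives the \emph{primitive Abel--Jacobi invariant} of the cycle, a point of the torus
$$J_\pr(A)=(F^2H^3_\pr(A,\CC))^*/H^3_\pr(A,\ZZ)^*.$$
We call $A$ \emph{Hodge generic} if its Mumford--Tate group is $\GSp_{2g}$. The invariant then depends only on the class of the cycle modulo algebraic equivalence.

Every curve $\Gamma\subset A$ gives a homologically trivial cycle $\Gamma-\Gamma^-$, where $\Gamma^-=(-1)_*\Gamma$. If $A$ is Hodge generic and $\Gamma$ is a complete intersection, the invariant of this cycle is zero.

\subsubsection{The known cases.}
For a very general curve in its Jacobian, the invariant has infinite order, by the work of G.~Ceresa \cite{Cer} and B.~Harris \cite{Har}; see also \cite{Hain}. For $g=3$, where almost all principally polarized abelian varieties are Jacobians, M.~Nori \cite{Nori} deduced that the Griffiths group of the very general one has infinite rank. For $g\geqslant 4$, on the contrary, Nori showed that all primitive Abel--Jacobi invariants on a very general abelian variety are torsion; see \cite{Fak,Pir}. The first family has $3g-3$ moduli and the last has $g(g+1)/2$. We settle the question for all Hodge generic families in between.

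\subsection{Results}

By a \emph{family with $D$ moduli} we mean a polarized abelian scheme $\A\to S$ over a smooth connected complex variety of dimension $D$, whose moduli map is generically finite onto its image. It is \emph{Hodge generic} if one fiber is, in which case the very general fiber is. A \emph{normal function} is an admissible normal function \cite{Sai} with values in the tori $J_\pr(\A_z)$. Families of homologically trivial $1$-cycles define normal functions. The base $S$ may be an arbitrary generically finite cover of its image, as is necessary to reach all the cycles of a very general fiber.

\subsubsection{The bound on the number of moduli.}

\begin{theom}[\ref{theo-bound}]
Let $g\geqslant4$. A Hodge generic family of abelian varieties of dimension $g$ that carries a non-torsion normal function has at most $3g-3$ moduli.
\end{theom}

The Jacobians show that the bound is sharp for every $g$. Example \ref{expl-product} shows that a genericity assumption is needed.

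\subsubsection{A characterization of Jacobians.}
The Schottky problem asks for properties that distinguish Jacobians among abelian varieties. Our main result is that the theorem of Ceresa provides such a property.

\begin{theom}[\ref{theo-schottky}]
Let $g\geqslant4$, and let $\A\to S$ be a Hodge generic family of abelian varieties of dimension $g$ with $3g-3$ moduli that carries a non-torsion normal function. After replacing $S$ by a variety \'etale over it, there is a family $C\to S$ of smooth curves of genus $g$, dominating $\M_g$, such that $\A_z$ is isogenous to the Jacobian of $C_z$ for every $z$.
\end{theom}

Matsusaka's classical criterion starts from a curve of minimal class. Here nothing is assumed on the class or the genus of any curve, and the normal function need not come from a cycle. On the other hand, the statement concerns families and holds up to isogeny, like its hypothesis.

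\subsubsection{Consequences for cycles.}

\begin{theom}[\ref{theo-cycles}]
Let $A$ be a very general fiber of a Hodge generic family of dimension $g\geqslant4$ with at least $3g-3$ moduli. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $A$ is isogenous to a Jacobian;
\item for some curve $\Gamma\subset A$, the primitive Abel--Jacobi invariant of $\Gamma-\Gamma^-$ has infinite order;
\item some homologically trivial $1$-cycle on $A$ has a primitive Abel--Jacobi invariant of infinite order.
\end{enumerate}
\end{theom}

For instance, these invariants are all torsion on a very general Prym variety of any dimension $g\geqslant 4$ (Corollary \ref{coro-prym}).

\subsubsection{The method and its sources.}
We study a normal function along the subvarieties of $S$ on which $k$ holomorphic differentials have constant periods. The case $k=3$ gives the bound. In the case of equality, $k=2$ gives an isomorphism between two vector spaces of dimension $g-2$. For a curve in an abelian surface, it corresponds to the identification of the normal bundle with the canonical bundle. Finally, $k=1$ gives commuting matrices of size $2g-2$, whose joint spectrum turns out to be a hyperplane section of a canonical curve.

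Several ingredients come from earlier work. Infinitesimal invariants of normal functions are due to P.~Griffiths \cite{GriIII}, and the passage from flatness to torsion is the argument of M.~Green and C.~Voisin \cite{Gre}. For the Ceresa cycle, our isomorphism is the adjoint construction of A.~Collino and G.~P.~Pirola \cite{CP}. They recover a genus $3$ curve from its infinitesimal invariant, and E.~Raviolo \cite{Rav} has a reconstruction result in higher genus. In these works the curve is given in advance, whereas we have to prove that it exists. Lemma \ref{lem-linear} is in the spirit of the converse of Abel's theorem \cite{GriAbel}. Proposition \ref{prop-adjoint} is modeled on the special geometry of Donagi and Markman \cite{DM}. Section \ref{sec-curves} is modeled on Rauch's variational formulas, in the form they take for Frobenius manifolds \cite{Dub}. The one deep input is the Ax--Schanuel theorem of \cite{BCFN,BT}. Theorems of this type were applied to the Ceresa normal function on $\M_g$ in \cite{GZ,KT}.

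\subsection{Plan of the paper}
Section \ref{sec-tools} collects the tools, none of which involves normal functions. Section \ref{sec-bound} proves the bound. Sections \ref{sec-curves} and \ref{sec-back} treat the case of equality: the former constructs a curve, and the latter computes its periods. Section \ref{sec-appl} contains the applications to cycles.

\section{Toolbox}\label{sec-tools}

Throughout, $\A\to S$ is a Hodge generic family of dimension $g\geqslant 4$ with $D>0$ moduli. We freely replace $S$ by a connected variety \'etale over it, which preserves all our hypotheses. In particular, we assume that the period map is an immersion. A point is \emph{very general} if it avoids a suitable countable union of proper closed analytic subsets.

\subsection{Periods of $k$ differentials}

\subsubsection{Local coordinates.}
Over a ball in $S$, we identify the spaces $H^1(\A_z,\CC)$ with a fixed symplectic space $H$. The subspaces $F_z=H^{1,0}(\A_z)$ are Lagrangian. For a suitable Lagrangian decomposition $H=V\oplus V^*$, we have
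$$F_z=\{v_\tau=v+\tau(z)v : v\in V\},\qquad \tau(z)\in\Sym^2V^*.$$
This identifies $F_z$ with $V$. Through $\dd\tau$, we view the tangent space $T=T_zS$ as a space of symmetric bilinear forms on $V$. The derivative along $\xi\in T$ is written $\partial_\xi$.

\subsubsection{Partial period maps.}
For $1\leqslant k<g$, let $X_k$ be the Grassmannian of isotropic $k$-planes in $H$, and let $\G_k\to S$ be the bundle of $k$-planes in $F_z$. Over the ball, the inclusions $F_z\subset H$ define a map $\pi:\G_k\to X_k$.

For $U\in\Gr(k,V)$, let $N_U$ be the space of linear maps $U\to V^*$ that are symmetric on $U\times U$. These spaces form a vector bundle $N$ of rank $d_k$. Taking graphs identifies its total space with the open set of isotropic $k$-planes that meet $V^*$ trivially. The complement of this open set has codimension $g-k+1\geqslant2$ in $X_k$. We have
$$\pi(z,U)=\tau(z)|_U\in N_U,\qquad \dim X_k=k(g-k)+d_k,$$
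with $d_1=g$, $d_2=2g-1$ and $d_3=3g-3$.

The map $\pi$ is a submersion at $(z,U)$ if and only if the restriction $T\to N_U$ is onto. Let $\Delta_k(z)\subset\Gr(k,V)$ be the set where this fails. For $U\notin\Delta_k(z)$, the equation $\tau|_U=\mathrm{const}$ defines a germ of submanifold $L_U\subset S$ of dimension $D-d_k$, called a \emph{leaf}. Its tangent space is
$$T_U=\{\xi\in T:\xi(U,\cdot)=0\}.$$

\subsection{Consequences of the Ax--Schanuel theorem}

Let $S'\subset S$ be an irreducible subvariety of positive dimension containing a Hodge generic point. Its connected algebraic monodromy group is normal in $G=\Sp(H)$ by \cite{And}. It is non-trivial since the period map is not constant, so it equals $G$. This applies in particular to $S$.

Let $\Omega\to S$ be the algebraic $G$-torsor of symplectic isomorphisms $H^1_{\mathrm{dR}}(\A_z)\to H$, and let $\Sigma\subset\Omega$ be a leaf of the Gauss--Manin connection. We use the following case of \cite[Theorem A]{BCFN}, in the form given in \cite[Section 3.1]{BT}.

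\begin{theo}\label{theo-AS}
Let $\widetilde\W\subset\Omega$ be an irreducible algebraic subvariety, and let $Y$ be a component of $\widetilde\W\cap\Sigma$. If $\dim\widetilde\W-\dim Y<\dim G$, then the Zariski closure of the image of $Y$ in $S$ has an algebraic monodromy group of dimension less than $\dim G$.
\end{theo}

\begin{lem}\label{lem-AS}
Let $X$ be a homogeneous space under $G$, let $\mathcal X\to S$ be the associated flat bundle, and let $\pi:\mathcal X\to X$ be its flat trivialization over a ball. Let $\W\subset\mathcal X$ be a locally closed algebraic subvariety. Let $Y\subset\W$ be a connected complex manifold of positive dimension on which $\pi$ is constant, and which has a point above a Hodge generic point of $S$. Then
$$\dim\W\geqslant\dim Y+\dim X.$$
\end{lem}

\begin{proof}
Put $x_0=\pi(Y)$. The preimage $\widetilde\W$ of $\W$ under the algebraic map $\Omega\to\mathcal X$, $\phi\mapsto\phi^{-1}(x_0)$, has dimension $\dim\W+\dim G-\dim X$. Its intersection with $\Sigma$ contains a copy of $Y$. If the inequality failed, Theorem \ref{theo-AS} would give a subvariety of positive dimension with small monodromy through a Hodge generic point. We have seen that there is none.
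\end{proof}

\begin{coro}\label{coro-AS}
Let $1\leqslant k<g$.
\begin{enumerate}[label=(\alph*)]
\item Let $Y\subset S$ be a germ of submanifold of positive dimension at a Hodge generic point. If the spaces $F_z$, $z\in Y$, contain a fixed $k$-plane of $H$, then $\dim Y\leqslant D-d_k$.
\item If $D\geqslant d_k$ and $z$ is general, then $\Delta_k(z)$ has codimension at least $D-d_k+1$.
\end{enumerate}
\end{coro}

\begin{proof}
For (a), apply Lemma \ref{lem-AS} to $\W=\G_k$.

For (b), the sets $\Delta_k(z)$ form a closed algebraic subset of $\G_k$, since the Gauss--Manin connection is algebraic. Let $\W$ be a component that dominates $S$. The generic rank $\rho$ of $\pi|_\W$ is less than $\dim X_k$. Suppose that $\dim\W\geqslant\dim X_k$. The fiber of $\pi|_\W$ through a very general point then has dimension $\dim\W-\rho>0$, and Lemma \ref{lem-AS} gives $\rho\geqslant\dim X_k$, a contradiction. Hence $\dim\W\leqslant\dim X_k-1$, which is the claim.
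\end{proof}

We shrink $S$ so that (b) holds at every point.

\subsection{A linearity criterion}

A holomorphic section $f$ of $(\Lambda^kF)^*$ can be viewed as a section of $\pi^*\OO(1)$ on $\G_k$, where $\OO(1)$ is the Pl\"ucker bundle of $X_k$.

\begin{lem}\label{lem-linear}
Assume $D\geqslant d_k$, and let $f$ be a holomorphic section of $(\Lambda^kF)^*$ near $z_0$. Suppose that for every $U$ outside an algebraic subset of codimension at least $2$ of $\Gr(k,F_{z_0})$, the germ of $f$ at $(z_0,U)$ is the pull-back of a holomorphic germ of section of $\OO(1)$. Then $f$ is the restriction of a constant linear form on $\Lambda^kH$.
\end{lem}

\begin{proof}
Take $V=F_{z_0}$, so that $\tau(z_0)=0$, and suppose that the conclusion fails. The constant forms $c$ for which $f-c$ vanishes to order at least $j$ at $z_0$ form a decreasing sequence of affine spaces with empty intersection. This sequence is eventually empty. After subtracting a constant form, we may thus assume that the vanishing order $j$ of $f$ cannot be increased. Let $f_j$ be the leading term of $f$, a homogeneous polynomial on $T$ with values in $\Lambda^kV^*$.

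Near an allowed $U$, write $f=\pi^*\sigma$. Expand $\sigma=\sum\sigma_i$ along the fibers of $N$, where $\sigma_i$ is a local section of $\Sym^iN^*\otimes\OO(1)$. As $T\to N_U$ is generically onto, the first non-zero term is $\sigma_j$, and it is determined by
$$\sigma_j(\xi|_U)=f_j(\xi)|_{\Lambda^kU}.$$
The sections $\sigma_j$ therefore glue. By Hartogs' theorem they extend to a section over $\Gr(k,V)$, which is algebraic. This is a section of $\OO(1)$ on the total space of $N$, and it extends to $X_k$ because the complement has codimension at least $2$. By the Borel--Weil theorem, it is given by a linear form $c$ on $\Lambda^kH$. Then $f-c$ vanishes to order greater than $j$, a contradiction.
\end{proof}

\subsection{Jordan blocks of Hessian matrices}

Let $M$ be a complex vector space with a non-degenerate symmetric bilinear form. A \emph{Hessian field} is a holomorphic field $X$ of self-adjoint endomorphisms on an open subset of $M$ such that
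$$K(m,m',m'')=\langle(\partial_mX)m',m''\rangle$$
is symmetric in its three arguments. A self-adjoint Jacobian matrix is a Hessian field.

\begin{lem}\label{lem-hessian}
Let $X$ be a Hessian field of constant Jordan type, let $\mu$ be one of its eigenvalues, and put $Y=X-\mu$. Suppose that at some point there are a vector $m_0$ and an integer $d\geqslant1$ with $Y^{d+1}m_0=0$ and $\langle Y^dm_0,m_0\rangle\neq0$. Then the derivative of $\mu$ along $Y^dm_0$ vanishes at this point.
\end{lem}

\begin{proof}
Identify $R=\CC[y]/(y^{d+1})$ with $\CC[Y]m_0\subset M$. The bilinear form becomes $(f,f')\mapsto\lambda(ff')$ for a linear form $\lambda$ with $\lambda(y^d)\neq0$. It is non-degenerate, and $M=R\oplus R^\perp$ is an $X$-stable decomposition.

For $q\in R$, let $Z_q$ act as $q(Y)$ on $R$ and as $0$ on $R^\perp$. It commutes with $X$. In a holomorphic Jordan frame, one sees that $\partial_mX$ is the sum of a commutator with $X$ and of an operator that acts as $\partial_m\mu$ on the generalized eigenspace of $\mu$. Hence
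\begin{equation}\label{eq-trace}
\tr(Z_q\,\partial_mX)=(d+1)\,q(0)\,\partial_m\mu.
\end{equation}

There is a symmetric polynomial $\kappa(y_1,y_2,y_3)\in R^{\otimes3}$ such that $K(f,f',f'')=\lambda^{\otimes3}(\kappa\cdot f\otimes f'\otimes f'')$ on $R$. Computing the trace in dual bases of $R$, equation \eqref{eq-trace} becomes
$$\lambda^{\otimes2}\big(\kappa(y_1,y,y)f(y_1)q(y)\big)=(d+1)\,q(0)\,\partial_f\mu\qquad(f,q\in R).$$
Therefore $\kappa(y_1,y,y)=h(y_1)y^d$ in $R^{\otimes2}$, where $h$ satisfies $\lambda(hf)\lambda(y^d)=(d+1)\partial_f\mu$.

The homogeneous part $\kappa_d$ of degree $d$ is not affected by the truncations, so $\kappa_d(y_1,y,y)=h(0)y^d$ as polynomials. Its derivative with respect to $y_1$ vanishes at $(1,1,1)$. By symmetry, so do the two other partial derivatives. Euler's identity gives $d\cdot h(0)=0$. Taking $f=y^d$, we obtain $\partial_f\mu=0$.
\end{proof}

\section{Normal functions and the bound on the number of moduli}\label{sec-bound}

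\subsection{Local description}

Let $\nu$ be a normal function. Over a ball, it lifts to a holomorphic family $\widetilde\nu_z$ of linear forms on the primitive part $\Lambda^3_\pr H$. We extend these forms to $\Lambda^3H$ by zero on the other Lefschetz summand. The lift is unique up to a constant integral form and a family of forms vanishing on $F^2\Lambda^3H=F_z\wedge F_z\wedge H$. Griffiths transversality says that
\begin{equation}\label{eq-horizontal}
\partial_\xi\widetilde\nu\ \text{ vanishes on }\Lambda^3F_z\quad\text{for all }\xi\in T.
\end{equation}

Define $f_z\in\Lambda^3V^*$ and $b_z:\Lambda^2V\to V$ by
$$f_z(u,v,w)=\widetilde\nu_z(u_\tau,v_\tau,w_\tau),\qquad y\big(b_z(u,v)\big)=\widetilde\nu_z(u_\tau,v_\tau,y)\quad(y\in V^*).$$
Equation \eqref{eq-horizontal} gives
\begin{equation}\label{eq-df}
\partial_\xi f(u_1,u_2,u_3)=\sum_{\mathrm{cyc}}\xi\big(b(u_1,u_2),u_3\big),
\end{equation}
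where the sum runs over cyclic permutations. Put $[u,v]_\xi=\partial_\xi b(u,v)$. The symmetry of the second derivatives of $f$ and $\tau$ gives, for $\xi,\xi'\in T$,
\begin{equation}\label{eq-cocycle}
\sum_{\mathrm{cyc}}\xi'\big([u_1,u_2]_\xi,u_3\big)=\sum_{\mathrm{cyc}}\xi\big([u_1,u_2]_{\xi'},u_3\big).
\end{equation}

\begin{lem}\label{lem-torsion}
Assume $D\geqslant3g-3$. If on some ball $f$ is the restriction of a constant linear form $c$, then $\nu$ is torsion.
\end{lem}

\begin{proof}
The elements of $\Lambda^3F_z$ are primitive, so we may view $c$ as a form on $\Lambda^3_\pr H$. Both $\sigma=\widetilde\nu-c$ and its derivatives vanish on $\Lambda^3F_z$. Hence $\sigma$ vanishes on the derivative $\xi\cdot u$ of $u_{1,\tau}\wedge u_{2,\tau}\wedge u_{3,\tau}$ along any $\xi\in T$. This derivative depends only on $\xi|_U$, where $U=\langle u_1,u_2,u_3\rangle$. As $T\to N_U$ is generically onto, $\sigma(\xi\cdot u)=0$ for all $\xi\in\Sym^2V^*$ and all $u$. These vectors span a non-zero $\mathrm{GL}(V)$-stable subspace of
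$$(F^2/F^3)\Lambda^3_\pr H=\ker(\Lambda^2V\otimes V^*\to V),$$
which is irreducible. Thus $\sigma$ vanishes on $F^2$, and $c$ is a lift of $\nu$.

By analytic continuation, $c$ lifts $\nu$ on the universal cover of $S$. For $\gamma\in\pi_1(S)$, the form $\gamma c-c$ is then the sum of an integral form and of a constant form vanishing on all the spaces $F^2$. The latter is zero because the monodromy acts irreducibly on $\Lambda^3_\pr H$. So the class of $c$ in $(\Lambda^3_\pr H_\QQ)^*\otimes_\QQ(\CC/\QQ)$ is invariant, and hence zero. Thus $c$ is rational and $\nu$ is torsion.
\end{proof}

\subsection{The bound}

\begin{theo}\label{theo-bound}
Let $g\geqslant4$. A Hodge generic family of abelian varieties of dimension $g$ that carries a non-torsion normal function has at most $3g-3$ moduli.
\end{theo}

\begin{proof}
Suppose $D\geqslant3g-2$. By Corollary \ref{coro-AS}(b), the set $\Delta_3(z_0)$ has codimension at least $2$. For $U$ outside this set, $\pi$ is a submersion at $(z_0,U)$. By \eqref{eq-df}, the section $f$ is constant along the fibers of $\pi$, so it is locally a pull-back. Lemmas \ref{lem-linear} and \ref{lem-torsion} show that the normal function is torsion.
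\end{proof}

\subsection{The adjoint map}

\emph{From here to the end of Section \ref{sec-back}, we assume that $D=3g-3$ and that $\nu$ is not torsion.}

\begin{defi}
For a plane $W=\langle w,x\rangle\subset V$, the \emph{adjoint map} is
$$a_{w,x}:T_W\longrightarrow V/W,\qquad\xi\longmapsto[w,x]_\xi \bmod W.$$
\end{defi}

It depends only on $w\wedge x$. For general $W$, both spaces have dimension $g-2$.

For $\xi\in T_W$, the vector $[w,x]_\xi$ represents the linear form $(\partial_\xi\widetilde\nu)(w_\tau,x_\tau,\cdot)$ on $H/F_z$. Since $w_\tau$ and $x_\tau$ have zero derivative along $\xi$, this form does not depend on the lift $\widetilde\nu$. Moreover, \emph{the adjoint map is algebraic over $S$}. Indeed, $\nu$ defines an admissible variation of mixed Hodge structure, whose connection and Hodge filtration are algebraic. One may take $\widetilde\nu=e_\ZZ-e_F$, with $e_\ZZ$ flat and $e_F$ an algebraic section of $F^0$. Then $\nabla\widetilde\nu=-\nabla e_F$ is algebraic.

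\begin{prop}\label{prop-adjoint}
For general $(z,W)$, the adjoint map is an isomorphism.
\end{prop}

\begin{proof}
On a leaf $L_W$, the vectors $w_\tau$ and $x_\tau$ are constant, and span a plane $W_\tau\subset H$. Define
$$y:L_W\longrightarrow (W_\tau^\perp)^*\simeq H/W_\tau,\qquad y(z)=\widetilde\nu_z(w_\tau,x_\tau,\cdot).$$
Up to sign, the differential of $y$ is the adjoint map followed by the inclusion $F_z/W_\tau\subset H/W_\tau$. Let $r$ be its generic rank.

Suppose that $0<r<g-2$. At a very general $(z,W)$, the fiber of $y$ is a manifold of positive dimension. Along this fiber the image of $\dd y$ is constant, being the tangent space to the image of $y$. So the spaces $F_z$ contain a fixed subspace of dimension $r+2\geqslant3$. This contradicts Corollary \ref{coro-AS}(a), as $D-d_3=0$.

Suppose that $r=0$. For $W\notin\Delta_2(z_0)$, the function $y$ is constant on the leaves near $(z_0,W)$, so it is a holomorphic function of $(w_\tau,x_\tau)$. Since $f(w,x,v)=y(v_\tau)$, the section $f$ is a pull-back from $X_3$ near $(z_0,U)$ for every $3$-plane $U\supset W$. By Corollary \ref{coro-AS}(b), the set $\Delta_2(z_0)$ has codimension at least $g-1\geqslant2$. So does the set of $3$-planes all of whose $2$-planes lie in $\Delta_2(z_0)$, as one sees on the variety of flags $W\subset U$. Lemmas \ref{lem-linear} and \ref{lem-torsion} show that $\nu$ is torsion, a contradiction.
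\end{proof}

\section{From normal functions to curves}\label{sec-curves}

\subsection{Commuting matrices}

Fix a very general pair $(z_0,w)$ with $w\in V$, and put $V_w=V/\CC w$. The leaf $L_w$ has dimension $2g-3$, and its tangent space $T_w$ lies in $\Sym^2V_w^*$. Consider
$$M=V_w\oplus V_w^*,\qquad\langle(v,y),(v',y')\rangle=y(v')+y'(v).$$
This space has dimension $2g-2$, and $V_w$ is its own orthogonal. For $v\in V_w$, define
$$\Phi_v:L_w\times\CC\longrightarrow M,\qquad\Phi_v(z,t)=\big(b_z(w,v)+tv,\ (\tau(z)-\tau(z_0))v\big).$$
Its differential sends a tangent vector $\widehat\xi=(\xi,t)$ to $([w,v]_\xi+tv,\ \xi v)$. Equation \eqref{eq-cocycle} for the triple $(w,v,v')$, together with the symmetry of the forms $\xi$, says that
\begin{equation}\label{eq-sym}
\langle\dd\Phi_v(\widehat\xi),\dd\Phi_{v'}(\widehat\xi')\rangle=\langle\dd\Phi_v(\widehat\xi'),\dd\Phi_{v'}(\widehat\xi)\rangle.
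\end{equation}

For $x\neq0$ in $V_w$, the projection $\widehat\xi\mapsto\xi$ identifies $\ker\dd\Phi_x$ with $\ker a_{w,x}$. Fix a general $x$. By Proposition \ref{prop-adjoint}, $\Phi_x$ is a local isomorphism, and we use it as a chart. Let
$$X_v=\dd\Phi_v\circ(\dd\Phi_x)^{-1}\in\mathrm{End}(M)$$
be the Jacobian matrix of $\Phi_v$ in this chart. Equation \eqref{eq-sym} with $v'=x$ shows that $X_v$ is self-adjoint, hence a Hessian field. For arbitrary $v'$, it then shows that $X_v$ and $X_{v'}$ commute. Finally $X_x=\mathrm{id}$, and evaluating on $\partial_t$ gives $X_vx=v$.

\begin{prop}\label{prop-semisimple}
The operators $X_v$ are simultaneously diagonalizable, with joint eigenspaces of dimension $1$.
\end{prop}

\begin{proof}
\textbf{Step A: the joint eigenvectors.} Let $s\neq0$ satisfy $X_vs=\mu(v)s$ for all $v$, where $\mu\in V_w^*$ and $\mu(x)=1$. Then $\langle s,v\rangle=\langle s,X_vx\rangle=\mu(v)\langle s,x\rangle$. Write $s=\dd\Phi_x(\xi,t)$, so that $\dd\Phi_v(\xi,t)=\mu(v)s$. Pairing with $V_w$ gives
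\begin{equation}\label{eq-rankone}
\xi=\langle s,x\rangle\,\mu^2.
\end{equation}
If $\langle s,x\rangle=0$, then $\xi=0$ and $tv=\mu(v)s$ for all $v$, with $t\neq0$. This is impossible since $\dim V_w>1$. So no joint eigenvector is orthogonal to $x$, and each joint eigenspace is a line.

\textbf{Step B: there are no Jordan blocks.} Near our very general point, the joint generalized eigenspaces have constant dimension and vary holomorphically. Suppose that one of them, $M_0$, has dimension greater than $1$. Let $\mu$ be its eigenvalue and $\CC s$ its eigenline.

On $M_0$, the operators $Y_v=X_v-\mu(v)$ are nilpotent, commute, and are not all zero. At a general point, let $d\geqslant1$ be the largest length of a non-zero product of these operators. By polarization, $Y_v^d\neq0$ for general $v$. Its image is killed by all the $Y_{v'}$, so it is $\CC s$. Being self-adjoint, $Y_v^d$ is a non-zero multiple of $\langle s,\cdot\rangle s$. The component $m_0$ of $x$ in $M_0$ therefore satisfies $\langle Y_v^dm_0,m_0\rangle\neq0$. Lemma \ref{lem-hessian} gives $\partial_s\mu(v)=0$. By continuity, $\partial_s\mu=0$ identically.

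Thus $\mu$ is constant along an integral curve of $s$. By \eqref{eq-rankone}, this curve projects to a curve in $L_w$ along which $\dd\tau$ is a non-zero multiple of $\mu^2$. So $\tau$ is constant on the hyperplane $\ker\mu\subset V$, which has dimension $g-1\geqslant3$. Taking the curve through $z_0$ contradicts Corollary \ref{coro-AS}(a).
\end{proof}

Let $s_1,\dots,s_{2g-2}$ be an orthonormal basis of joint eigenvectors, and put
$$\psi_j=\langle s_j,\cdot\rangle|_{V_w}\in V_w^*,\qquad E_j=\psi_j^2,\qquad p_j=[\psi_j]\in\PP(V^*).$$
The eigenvalue of $s_j$ is $\psi_j/\psi_j(x)$, so the points $p_j$ are distinct. They lie in the hyperplane $w^\perp$. The vectors $\widehat E_j=(\dd\Phi_x)^{-1}(\psi_j(x)s_j)$ form a basis of $T_w\oplus\CC$, and
\begin{equation}\label{eq-diagonal}
\dd\Phi_v(\widehat E_j)=\psi_j(v)s_j\qquad(v\in V_w).
\end{equation}
By \eqref{eq-rankone}, $\widehat E_j$ projects to $E_j\in T_w$. Since $\sum_j\psi_j(v)s_j=v$, we have $\sum_j\widehat E_j=\partial_t$. We deduce that
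\begin{equation}\label{eq-span}
\sum_jE_j=0,\qquad\text{any $2g-3$ of the $E_j$ form a basis of }T_w.
\end{equation}
Equation \eqref{eq-diagonal} also describes the adjoint map for every $x\neq 0$. Its kernel is spanned by the $E_j$ with $\psi_j(x)=0$, and if there are none,
\begin{equation}\label{eq-inverse}
a_{w,x}^{-1}(v)=\sum_j\frac{\psi_j(v)}{\psi_j(x)}E_j.
\end{equation}
In particular, the $E_j$ are the residues of the rational $1$-form $a_{w,x}^{-1}(\dd x)$. They are thus intrinsic, and are algebraic functions of $z\in S$ and $w\in F_z$. The identities that we prove for very general $(z,w)$ extend by continuity to general $(z,w)$.

\subsection{The variational formula}

Write $\partial_i$ for the derivative along $E_i$ on the leaf $L_w$.

\begin{prop}\label{prop-rauch}
For $i\neq j$, one has $\partial_i\psi_j\in\CC\psi_i$.
\end{prop}

\begin{proof}
Write $[\widehat E_i,\widehat E_j]=\sum_k\epsilon_k\widehat E_k$. Apply this vector field to $\Phi_v$, use \eqref{eq-diagonal}, and pair with $s_k$ for $k\neq i,j$. This gives
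$$\langle\partial_is_j,s_k\rangle\,\psi_j-\langle\partial_js_i,s_k\rangle\,\psi_i=\epsilon_k\psi_k.$$
Hence $\langle\partial_is_j,s_k\rangle=0$ unless $p_k$ lies on the line through $p_i$ and $p_j$. We also have
$$\langle\partial_is_j,s_j\rangle=0,\qquad\partial_i\psi_j=\sum_k\langle\partial_is_j,s_k\rangle\psi_k.$$
So $\partial_i\psi_j$ always lies in the span of $\psi_i$ and $\psi_j$, and it remains to show that no three of the points are collinear.

Suppose that $\psi_i,\psi_j,\psi_k$ span a plane $\Pi$ at our very general point, and hence nearby. The plane $\Pi$ is spanned by $\psi_j$ and $\psi_k$, so it is constant along $E_i$. Likewise it is constant along $E_j$ and $E_k$. These three vector fields lie in $\Sym^2\Pi$, and are independent by \eqref{eq-span}. Composing their flows gives a germ of threefold at $z_0$ on which $\tau$ is constant on $\Pi^\perp$, a space of dimension $g-2$. Corollary \ref{coro-AS}(a) bounds the dimension of such a germ by $0$ if $g\geqslant5$ and by $2$ if $g=4$. This is a contradiction.
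\end{proof}

\subsection{The curve and its differentials}

We now fix a general $z$ and let $w$ vary.

\begin{prop}\label{prop-curve}
There is a reduced curve $B_z\subset\PP(V^*)$ of degree $2g-2$ whose section by a general hyperplane $w^\perp$ is $\{p_1(w),\dots,p_{2g-2}(w)\}$. Its normalization carries a $V^*$-valued rational $1$-form $\varpi$, non-zero on each component, with the following property. If $\varpi=P(u)\dd u$ in a local coordinate, then $[P(u)]$ is the point of $B_z$ with coordinate $u$, and
\begin{equation}\label{eq-residue}
E_j(w)=\frac{P^2}{P'(w)}\quad\text{evaluated at }p_j(w),
\end{equation}
where $P'=\dd P/\dd u$ and $P'(w)$ is the value of this linear form on $w$.
\end{prop}

\begin{proof}
\textbf{Step A: the points $p_j$ move on a curve.} Let $x_0$ be general in $\ker\psi_j(w)$, and let $t$ be small. The maps $a_{w,x_0}$ and $a_{w+tx_0,x_0}$ are equal. The kernel of the first is $\CC E_j(w)$. The kernel of the second is spanned by those $E_k(w+tx_0)$ for which $\psi_k(w+tx_0)$ vanishes on $x_0$, and by continuity only $k=j$ can occur. Hence $p_j(w+tx_0)=p_j(w)$.

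The differential of $w\mapsto p_j(w)$ thus vanishes on the hyperplane $\ker\psi_j(w)$. This map is not constant, since $p_j(w)\in w^\perp$. So it has rank $1$. Being algebraic, the points $p_j(w)$ sweep out a dense subset of an algebraic curve $B_z$.

Consider the incidence variety of pairs $(w,p)$ with $p\in B_z\cap w^\perp$. It has one component of dimension $g$ above each component of $B_z$. The pairs $(w,p_j(w))$ are therefore dense in it. This proves the statement on hyperplane sections, and gives the degree.

\textbf{Step B: the differential form.} Let $p(u)\in V^*$ be a local parametrization of $B_z$ at $p_j$. For $v\in V$, write $v(u)$ for the value of $p(u)$ on $v$, and $v'(u)$ for its derivative. Let $u_w$ be the simple zero of $w(u)$, and write $E_j(w)=\rho(w)p(u_w)^2$.

Take $x_0$ and $t$ as above, $x=x_0+\varepsilon x_1$ with $x_1$ general, and $\widetilde w=w+tx$. Then
$$u_{\widetilde w}-u_w=-\frac{t\varepsilon x_1}{w'+tx_0'}+O(\varepsilon^2),\qquad\lim_{\varepsilon\to0}\frac{x(u_{\widetilde w})}{x(u_w)}=\frac{w'}{w'+tx_0'},$$
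where the right-hand sides are evaluated at $u_w$. We have $a_{w,x}^{-1}=a_{\widetilde w,x}^{-1}$. In formula \eqref{eq-inverse} for each of these maps, only the $j$-th term has a pole at $\varepsilon=0$. Comparing the poles gives
$$\rho(w+tx_0)\,(w'+tx_0')=\rho(w)\,w'.$$
Hence $\rho(w)w'(u_w)=r(u_w)$ depends only on the point $u_w$. Put $P=rp$. The form $P\,\dd u$ is unchanged when $p$ is rescaled or $u$ is changed. It is rational, because $E_j$ is a rational function on the incidence variety. Finally $P^2/P'(w)=rp^2/w'=E_j(w)$.
\end{proof}

\begin{rem}
Formula \eqref{eq-residue} reads $E_j(v_1,v_2)=\operatorname{Res}_{p_j}\varpi(v_1)\varpi(v_2)/\varpi(w)$. For a canonical curve, this is the Schiffer variation at a zero of $w$. At this stage, however, $B_z$ might be reducible or singular, and $\varpi$ might have poles.
\end{rem}

\section{From curves back to abelian varieties}\label{sec-back}

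The curves $B_z\subset\PP(F_z^*)$ and the forms $\varpi$ depend algebraically on $z$. After an \'etale base change, we may assume that the normalization of $B_z$ is a disjoint union of fibers of smooth projective families $C\to S$ of connected curves. We call these families the \emph{components}. We may also assume that the poles of $\varpi$ lie along disjoint sections and have constant orders. A component is a \emph{line} if its image in $\PP(F_z^*)$ is one.

\subsection{Variation of the differentials}

Let $z$ be general, and let $q\in V^*$ represent a general point of some component of $B_z$. Then $\xi=q^2$ belongs to $T$. Let $C$ be a component that is not a line through $[q]$.

\begin{prop}\label{prop-variation}
In this situation, the following hold.
\begin{enumerate}[label=(\alph*)]
\item If $\varpi$ is holomorphic on $C$, then $\partial_\xi\int_\gamma\varpi(v)=0$ for all $\gamma\in H_1(C_z,\ZZ)$ and all $v\in\ker q$.
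\item If $p_0(z)\in V^*$ represents the image of a pole of $\varpi$ on $C$, then $\partial_\xi p_0\in\CC p_0+\CC q$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\varpi=P(z,u)\dd u$ in a local fiber coordinate, and let a dot denote $\partial_\xi$ at fixed $u$. Take a general point $p$ of $C_z$ and a general $w$ whose hyperplane contains $p$ and $[q]$. Such a $w$ is general in $V$. Indeed, a general hyperplane contains two distinct points on any two prescribed components, unless both are the same line.

We can thus apply Proposition \ref{prop-rauch} with $p_i=[q]$ and $p_j=p$. By \eqref{eq-residue}, we have $\psi_j=P/\sqrt{P'(w)}$, evaluated at the zero $u=u(z)$ of $P(w)$. With $\dot u=\partial_\xi u$, we get
\begin{equation}\label{eq-variation}
\dot P+\dot uP'-\frac{\dot P'(w)+\dot uP''(w)}{2P'(w)}\,P\in\CC q.
\end{equation}
The vectors $P,P',q$ are independent at a general point, since $C$ is not a line through $[q]$. So there are unique meromorphic functions $\alpha,\beta,\eta$ of $u$ with
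$$\dot P=\alpha P'+\beta P+\eta q.$$
At $p$ we have $P(w)=q(w)=0$. It follows that
$$\dot u=-\alpha,\qquad\dot P'(w)=(\alpha'+\beta)P'(w)+\alpha P''(w).$$
The coefficient of $P$ in \eqref{eq-variation} is therefore $\beta-\frac12(\alpha'+\beta)$. It must vanish, so $\beta=\alpha'$, that is,
\begin{equation}\label{eq-lie}
\dot P\equiv(\alpha P)'\pmod q.
\end{equation}

This says that the Lie derivative of the relative form $\varpi$ along the lift $\xi-\alpha\partial_u$ of $\xi$ vanishes modulo $q$. By the uniqueness of $\alpha$, these local lifts glue to a meromorphic lift along $C_z$. Representing $\gamma$ by a loop that avoids its poles, we get (a).

For (b), choose $u$ so that the pole is $u=0$ for all $z$. Up to rescaling $p_0$, we have $P=u^{-k}(p_0+O(u))$ with $k\geqslant1$. As $q$ is general, $p_0$ is non-zero modulo $q$. The left side of \eqref{eq-lie} has a pole of order at most $k$, so $\alpha P$ has a pole of order at most $k-1$. Hence $\alpha=\alpha_1u+O(u^2)$. The coefficient of $u^{-k}$ gives $\dot p_0\equiv(1-k)\alpha_1p_0$ modulo $q$.
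\end{proof}

\subsection{Absence of poles}

\begin{prop}\label{prop-nopole}
Some component is not a line, and $\varpi$ is holomorphic on it.
\end{prop}

\begin{proof}
Suppose not.

\textbf{Step A: a distinguished point.} We claim that there is an algebraic section $[p_0(z)]$ of $\PP(F_z^*)$ such that
\begin{equation}\label{eq-p0}
\partial_{q^2}\,p_0\in\CC p_0+\CC q\quad\text{for general $[q]$ on every component of }B_z.
\end{equation}
If some component is not a line, it carries a pole, and Proposition \ref{prop-variation}(b) gives the claim.

Otherwise all components are lines. On the first one, the non-zero form $\varpi$ has a pole, at a point $[p_0]$. Let $w$ tend to a general element of $\ker p_0$. By \eqref{eq-residue}, the term $E_j(w)$ belonging to a given line is unbounded if and only if this line carries a pole at $[p_0]$. Since $\sum_jE_j=0$, a second line does. A general point $[q]$ of any component lies off one of these two lines, and we apply Proposition \ref{prop-variation}(b) to that one.

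\textbf{Step B: a line that is constant along leaves.} Let $\varphi:T\to V^*/\CC p_0$ be the linear map $\xi\mapsto\partial_\xi p_0$. Let $W=\langle w,x\rangle$ be a general plane, with $w$ general and $x$ general in $\ker p_0$. By \eqref{eq-p0}, there are scalars $\eta_j$ with $\varphi(E_j)=\eta_j\psi_j$. Every $\xi\in T_W$ can be written $a_{w,x}^{-1}(v)$ with $v\in\ker p_0$. Using \eqref{eq-inverse} and \eqref{eq-span}, we find
$$\varphi(\xi)(x)=\sum_j\frac{\psi_j(v)}{\psi_j(x)}\,\eta_j\psi_j(x)=\sum_j\varphi(E_j)(v)=0.$$
Therefore the line $W\cap\ker p_0(z)$ is constant along the leaf $L_W$.

\textbf{Step C: the contradiction.} Let $X$ be the variety of flags in $H$ formed by a line in an isotropic plane. It has dimension $\dim X_2+1=4g-4$. In the associated flat bundle, the flags $W\cap\ker p_0(z)\subset W$, with $W\subset F_z$ general, form an algebraic subvariety $\W$ of dimension $(3g-3)+(2g-4)=5g-7$. By Step B, $\pi$ is constant on the lifts to $\W$ of the leaves $L_W$, which have dimension $g-2$. Lemma \ref{lem-AS} gives $5g-7\geqslant(g-2)+(4g-4)$, which is false.
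\end{proof}

\subsection{The isogeny}

\begin{theo}\label{theo-schottky}
Let $g\geqslant4$, and let $\A\to S$ be a Hodge generic family of abelian varieties of dimension $g$ with $3g-3$ moduli that carries a non-torsion normal function. After replacing $S$ by a variety \'etale over it, there is a family $C\to S$ of smooth curves of genus $g$, dominating $\M_g$, such that $\A_z$ is isogenous to the Jacobian of $C_z$ for every $z$.
\end{theo}

\begin{proof}
Let $C$ be a component given by Proposition \ref{prop-nopole}.

\textbf{Step A: the periods are flat.} For a locally constant class $\gamma\in H_1(C_z,\ZZ)$, let $f_\gamma$ be the section $v\mapsto\int_\gamma\varpi(v)$ of $F^*$. For general $(z,w)$, Proposition \ref{prop-variation}(a) shows that $f_\gamma(w)$ has zero derivative along each $E_j(w)$. These vectors span $T_w$, so $f_\gamma(w)$ is constant on the leaves $L_w$. By Corollary \ref{coro-AS}(b), the set $\Delta_1(z)$ is empty. Lemma \ref{lem-linear} with $k=1$ now shows that $f_\gamma$ is the restriction of a constant linear form $c_\gamma$ on $H$.

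The form $c_\gamma$ is unique, since the spaces $F_z$ span $H$. So $\gamma\mapsto c_\gamma$ is a morphism of local systems on $S$. Its transpose
$$\iota:H^1(\A_z,\CC)\longrightarrow H^1(C_z,\CC)$$
sends $v\in F_z$ to the class of the holomorphic form $\varpi(v)$. It is non-zero because $\varpi\neq0$. It is therefore injective, as the monodromy acts irreducibly on $H$.

\textbf{Step B: the curve is canonical.} Let $\mathcal L\subset K_{C_z}$ be the line bundle generated by the forms $\varpi(v)$. It is special, and $h^0(\mathcal L)\geqslant g$ by Step A. These forms map $C_z$ birationally onto a component of $B_z$, so $\deg\mathcal L\leqslant2g-2$. We are thus in the case of equality in Clifford's theorem. A multiple of a hyperelliptic pencil that is special does not define a birational map. Hence $\mathcal L=K_{C_z}$, of degree $2g-2$, and $C_z$ has genus $g$.

\textbf{Step C: rationality.} The map $\iota$ is now an isomorphism of irreducible complex local systems. By Schur's lemma, it spans the space of morphisms between them. This space is defined over $\QQ$, so a non-zero multiple of $\iota$ is rational. It sends $H^{1,0}(\A_z)$ onto $H^{1,0}(C_z)$, and is therefore an isomorphism of rational Hodge structures. This gives the isogeny. Finally, the period map of $C\to S$ is an immersion, like that of $\A\to S$. As $\dim S=3g-3$, the family dominates $\M_g$.
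\end{proof}

\section{Applications to algebraic cycles}\label{sec-appl}

\begin{theo}\label{theo-cycles}
Let $A$ be a very general fiber of a Hodge generic family of dimension $g\geqslant4$ with at least $3g-3$ moduli. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $A$ is isogenous to a Jacobian;
\item for some curve $\Gamma\subset A$, the primitive Abel--Jacobi invariant of $\Gamma-\Gamma^-$ has infinite order;
\item some homologically trivial $1$-cycle on $A$ has a primitive Abel--Jacobi invariant of infinite order.
\end{enumerate}
They all fail if the family has more than $3g-3$ moduli.
\end{theo}

\begin{proof}
Assume (i). The Ceresa normal function on $\M_g$ is not torsion \cite{Cer,Har,Hain}. The curves at which it takes a torsion value thus lie in countably many analytic subsets of dimension less than $3g-3$. The same holds for the polarized abelian varieties isogenous to their Jacobians, so $A$ is not one of them. Hence there is an isogeny $J(C)\to A$ such that $C-C^-$ has an invariant of infinite order. The isogeny respects primitive cohomology, since $A$ has Picard number $1$. The image of $C$ then satisfies (ii). Clearly (ii) implies (iii).

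Assume (iii). The relative Chow variety has countably many components. As $A$ is very general, the cycle is a member of a family of cycles over a smooth variety $S'$ that is dominant and generically finite over $S$, and $S'$ can be taken from a fixed countable list. The associated normal function is not torsion. By Theorem \ref{theo-bound}, the family has exactly $3g-3$ moduli. By Theorem \ref{theo-schottky}, its general fiber is isogenous to a Jacobian, which gives (i).
\end{proof}

\begin{rem}
Intersecting with $g-3$ copies of the polarization induces an isogeny between the intermediate Jacobians for cycles of codimension $2$ and of dimension $1$. So when (i) fails, the primitive Abel--Jacobi invariants of cycles of codimension $2$ on $A$ are torsion as well.
\end{rem}

\begin{coro}\label{coro-prym}
Let $A$ be the Prym variety of a very general connected \'etale double cover of a curve of genus $g+1$, with $g\geqslant4$. Every homologically trivial $1$-cycle on $A$ has a torsion primitive Abel--Jacobi invariant.
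\end{coro}

\begin{proof}
The Prym locus is irreducible of dimension $\min(3g,g(g+1)/2)>3g-3$, and its closure contains the Jacobian locus \cite{Bea}. It is therefore Hodge generic, and Theorem \ref{theo-cycles} applies.
\end{proof}

For $g=4,5$ the Prym locus is dense in the moduli space, and the corollary is Nori's theorem.

\begin{expl}\label{expl-product}
Consider the products $J(C)\times A'$, where $C$ has genus $3$ and $A'$ is principally polarized of dimension $g-3$. The Ceresa cycle of the first factor gives a non-torsion normal function. This family has $6+\binom{g-2}{2}$ moduli, which exceeds $3g-3$ for $g\geqslant9$. So Hodge genericity cannot simply be dropped from Theorem \ref{theo-bound}.
\end{expl}

\end{document}
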